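# Bertrand's question for $N$ bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** The periodic solutions of the two-body problem fill an open set of the phase space. We prove that this never happens with more bodies. In the Newtonian $N$-body problem, in the plane or in space, for any $N\ge 3$ and any positive masses, the solutions which are periodic, or periodic up to a rotation, form a set of measure zero. We also extend Bertrand's theorem of 1873 to $N\geq 3$ bodies in space: among the analytic laws of force with one of the usual behaviors at a collision, only Hooke's law gives a set of periodic solutions of positive measure. Both proofs use an analytic continuation, which the singularities are shown to be unable to stop.

## 1. Introduction

Two bodies attracting each other according to Newton's law, with a negative energy and a non-zero angular momentum, always come back to their initial relative state. Their periodic solutions thus fill an open set of the phase space.

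Bertrand [Ber] found in 1873 that only one other central force, Hooke's, behaves in this way. Darboux [Dar] listed in 1877 the analogous systems on the surfaces of revolution. Albouy and Zhao [AlZ] explained this list: up to local isometry, each item is a Kepler problem in constant curvature or a Darboux inverse of such a problem. All these results concern a single particle, whose motion is given by quadratures.

We ask the same question about the $N$-body problem. May one of its many periodic solutions, for some choice of the masses, have a neighborhood filled with periodic solutions? The theorems of non-integrability do not exclude this, since the resulting first integrals would only be defined on that neighborhood. Such a solution would give a negative answer to Herman's question [Her], which asks if the non-wandering set is nowhere dense in each energy level. We prove that there is none (see Theorem 6.1):

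*For any $N\geq 3$ and any positive masses, in the plane or in space, the solutions of the Newtonian $N$-body problem which are periodic up to a rotation form a meagre set of measure zero.*

In contrast, Hooke's law keeps all the solutions periodic whatever the number of bodies. We prove that this characterizes it (see Theorem 7.1):

*Consider $N\geq 3$ bodies in $\mathbb R^d$, $d\geq 3$, interacting through an admissible analytic law. If the periodic solutions form a set of positive measure, the law is Hooke's.*

Admissibility only concerns the behavior at a collision (see Definition 2.1). The laws of Newton, Yukawa, Manev, Lennard-Jones and Plummer are admissible. Nothing is assumed at large distances.

Periodicity is an analytic identity, so it should spread from an open set to a large part of the phase space. For three Newtonian bodies this is an easy consequence of Sundman's work [Sun], which provides a complete regularized flow when the angular momentum is non-zero, and this case may well have been noticed. With more bodies two obstacles appear.

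The first obstacle is the set of non-collision singularities, which do exist [Xia] and about whose size little is known (see [Qua]). We avoid it by observing that the action stays bounded along the continuation. The second obstacle is the set of collision orbits. It has measure zero ([Sa1], [FlK], see also [DuQ]), but a set of measure zero may be a wall. We bound its dimension (see Theorem 4.1). The only walls are the simple binary collisions in the plane, and for Newton's law the map $z\mapsto z^2$ takes us through them. Once the continuation is done, elementary inequalities satisfied by the periodic solutions give the contradiction.

We use the convergence of a collision to a single central configuration. This is a recent theorem of Wang and Yu [WaY], which followed the work of Moeckel and Montgomery [MoM] (see Remark 3.2). We need no hypothesis of finiteness or non-degeneracy on the central configurations. Remark 7.5 lists the laws that we leave undecided, and §8 is a timeline.

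## 2. Families of periodic solutions

We consider $N\geq 3$ bodies with masses $m_i>0$ and positions $q_i\in\mathbb R^d$, $d\geq 2$. The configurations $q$ such that $\sum m_iq_i=0$ form a vector space $E$ of dimension $n=d(N-1)$, with the scalar product $\langle q,q'\rangle=\sum m_i\,q_i\cdot q_i'$. Let $r_{ij}$ be the mutual distances and $\Delta\subset E$ the set where one of them vanishes. A *law* is a real analytic function $u:(0,+\infty)\to\mathbb R$. It defines the force function and the equation of motion
$$U(q)=\sum_{i<j}m_im_j\,u(r_{ij}),\qquad \ddot q=\nabla U. \tag{2.1}$$
Newton's law is $u=1/r$. Hooke's law is $u=u_0-br^2$, with $b>0$.

A *state* is a point $x=(q,v)$ of the phase space $\mathcal P=(E\setminus\Delta)\times E$. The flow $\phi_t$ is analytic. It preserves the energy $H=|v|^2/2-U$ and the angular momentum $C=\sum m_i\,q_i\wedge v_i$, whose values are denoted by $h$ and $c$. We call $\int|\dot q|^2dt$ the *action*. For Newton's law, $I=|q|^2$ satisfies the Lagrange-Jacobi identity
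$$\ddot I=|\dot q|^2+2h. \tag{2.2}$$

**2.1. Definition.** A law is *admissible* if, near $r=0$, it is of one of the following types.

- *Weakly singular:* $u=ar^{-\alpha}+\chi(r)$, with $a>0$, $0<\alpha<2$, and $\chi$, $r\chi'$, $r^2\chi''$ bounded.
- *Strongly singular:* $u\geq ar^{-2}$, with $a>0$.
- *With a repulsive core:* $u\to-\infty$ as $r\to0$.
- *Regular:* $\varrho\mapsto u(|\varrho|)$ extends as a $C^2$ function on $\mathbb R^d$.

**2.2. Definition.** We treat two cases together.

- In the *relative case*, the law is Newton's, $d=2$ or $3$, $G=SO(d)$ and $\mu=(H,C)$.
- In the *absolute case*, the law is admissible, $d\geq3$, $G$ is the trivial group and $\mu=H$.

A state $x$ is *$G$-periodic* if $\phi_T(x)=gx$ for some $T>0$ and $g\in G$. A *family* is a non-empty open subset of $\mathcal P$ with two analytic maps $x\mapsto T(x)>0$ and $x\mapsto g(x)\in G$ such that $\phi_{T(x)}(x)=g(x)x$.

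**2.3. Lemma.** If there is no family, the $G$-periodic states form a meagre set of measure zero.

**Proof.** The triples $(x,T,g)$ such that $\phi_T(x)=gx$ form an analytic subset of the open subset of $\mathcal P\times(0,+\infty)\times G$ where $\phi_T(x)$ is defined. An analytic set is a countable union of analytic submanifolds [Loj]. If the projection on $\mathcal P$ of one of them were a submersion at some point, a local section would give a family. By Sard's theorem the projection of the set has measure zero. Being a countable union of compact sets, it is also meagre. QED

The next lemma is the classical relation between period and energy (see [Gor]), in a form which allows for the rotations.

**2.4. Lemma.** Near a point of a family where $\mu$ is a submersion, $T$ and the action $J=\int_0^T|\dot q|^2dt$ are analytic functions of $\mu$. In the absolute case $dJ/dh=T$. In the relative case $J=-2hT$.

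**Proof.** Fix such a point $x$. Let $A$ be the derivative at $x$ of the symplectic map $g(x)^{-1}\phi_{T(x)}$, in which $g(x)$ and $T(x)$ are frozen. Let $X_H$ be the Hamiltonian vector field. Differentiating the identity which defines the family, we get, for any tangent vector $\eta$,
$$\eta-A\eta=dT(\eta)\,X_H(x)+\xi(\eta)\,x, \tag{2.3}$$
where $\xi(\eta)$ is in the Lie algebra of $G$.

The right-hand side is orthogonal to $\ker d\mu$ for the symplectic form $\omega$, and $A$ preserves $\ker d\mu$. Thus, for $\eta\in\ker d\mu$ and any $\eta'$,
$$\omega(\eta',A\eta)=\omega(A\eta',A\eta)=\omega(\eta',\eta).$$
So $A\eta=\eta$. As $\mu$ is a submersion, $X_H(x)$ is not tangent to the orbit of $G$, and (2.3) gives $dT(\eta)=0$. Hence $T$ is locally a function of $\mu$.

In the relative case we integrate (2.2) from $0$ to $T$. In the absolute case, the integral of the Lagrangian over a period is $J-HT$, and the formula of the first variation gives $d(J-HT)=-H\,dT$. QED

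## 3. The approach to a collision

**Binary collisions in the plane.** Take Newton's law with $d=2$, identify the plane with $\mathbb C$, and consider a region where only the bodies 1 and 2 may come close. Their relative position $\varrho$ satisfies $\ddot\varrho=-(m_1+m_2)\varrho/|\varrho|^3+f$, where $f$ is an analytic function of the configuration. Following Levi-Civita [LeC], we set
$$\varrho=z^2,\qquad dt=|z|^2d\sigma,\qquad e=\frac{|\dot\varrho|^2}{2}-\frac{m_1+m_2}{|\varrho|},$$
and we get
$$2z_{\sigma\sigma}=ez+|z|^2\bar zf,\qquad e_\sigma=2\,\Re(\bar fzz_\sigma),\qquad 2|z_\sigma|^2=m_1+m_2+e|z|^2. \tag{3.1}$$
The equations for the center of mass of the pair and for the other bodies are just multiplied by $|z|^2$. The whole system is analytic at $z=0$, where $z_\sigma\neq0$.

*From now on, for Newton's law in the plane and only in this case, the solutions are continued through these simple binary collisions*, and $\phi_t$ denotes the continued flow. The instants of collision are isolated, and $H$ and $C$ are conserved. The quantities $q(t)$ and $\dot I(t)$ are continuous functions of $t$ and of the initial state $x$. The state $\phi_t(x)$ is analytic in $(t,x)$ where $t$ is not an instant of collision. So is the action on $[0,t]$, by (2.2).

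**The clusters.** Take now any weakly singular law, and a solution on $[0,t_*)$, $t_*<\infty$, such that $q(t)\to q_*\in\Delta$ as $t\to t_*$. The bodies which coincide in $q_*$ form a *cluster*, an isolated body counting as a cluster. Let $k<N$ be the number of clusters.

Write $q=y+w$, where $w$ is obtained by putting each body at the center of mass of its cluster. This decomposition is orthogonal. The vector $y$ tends to zero in a space of dimension
$$\nu=d(N-k).$$
We have $U=U_0(y)+R(y)+W(y,w)$. Here $U_0$ and $R$ gather respectively the terms $am_im_jr_{ij}^{-\alpha}$ and $m_im_j\chi(r_{ij})$ inside the clusters, while $W$ is analytic near $(0,q_*)$. We set
$$\beta=\frac2{2+\alpha},\qquad \gamma=2\beta-1\in(0,1),\qquad \tau=t_*-t=e^{-s},\qquad \epsilon=\tau^{1-\beta},\qquad y=\tau^\beta Y.$$
A prime will denote $d/ds$. The equation of motion for $y$ becomes
$$Y''=\gamma Y'+\nabla\Phi(Y)+\psi, \tag{3.2}$$
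where
$$\Phi=U_0+\tfrac12\beta(1-\beta)|Y|^2,\qquad \psi=\tau^{2-\beta}(\nabla R+\nabla_yW)(\tau^\beta Y,w).$$

**3.1. Proposition.** There is no collision on some interval $(t_0,t_*)$. As $t\to t_*$, the velocity $\dot w$ converges, $Y'\to0$, and $Y$ converges to a critical point of $\Phi$ at which $U_0$ is finite.

**Proof.** We work near $t_*$. The letters $\kappa$ and $K$ denote various positive constants.

*The size.* As $\ddot w=\nabla_wW$ is bounded, $\dot w$ converges. The conservation of energy then gives
$$\tfrac12|\dot y|^2=U_0(y)+O(1). \tag{3.3}$$
Let $S=|y|^2$. Since $\langle y,\nabla R\rangle$ is bounded,
$$\ddot S=2|\dot y|^2-2\alpha U_0+O(1)=(2-\alpha)|\dot y|^2+O(1)\geq\kappa S^{-\alpha/2}. \tag{3.4}$$
In the continued case $\dot S$ is absolutely continuous through the binary collisions, so these relations may still be integrated. The function $S$ is non-negative, strictly convex, and tends to zero. It is thus positive and decreasing, and
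$$S(t)\geq\int_t^{t_*}(t'-t)\ddot S(t')\,dt'\geq\kappa\tau^2S(t)^{-\alpha/2}.$$
This means $S\geq\kappa\tau^{2\beta}$. Let $F=S^{1/(2\beta)}$. From (3.4) and $\dot S^2\leq4S|\dot y|^2$ we get
$$\ddot F=\frac{S^{(\alpha-2)/4}}{2\beta}\Bigl(\ddot S-\frac{2-\alpha}4\,\frac{\dot S^2}S\Bigr)\geq-KS^{(\alpha-2)/4}\geq-K\tau^{-\gamma}.$$
The last term is integrable and $\dot F\leq0$. So $\dot F$ is bounded and $F\leq K\tau$. Consequently $Z=|Y|^2=(F/\tau)^{2\beta}$ stays between two positive constants, and $Z'$ is bounded.

*The shape.* In the new variables, (3.3) and (3.4) read
$$\tfrac12|Y'-\beta Y|^2=U_0(Y)+O(\epsilon^2),\qquad Z''-Z'=(2-\alpha)|Y'|^2+O(\epsilon^2).$$
The second relation gives $\int^\infty|Y'|^2ds<\infty$. So the oscillation of $Y$ on $[s,s+1]$ tends to zero. By the first relation, this interval contains an instant where $U_0(Y)\leq K$. Therefore $Y$ eventually stays in a compact set where $U_0$ is finite, which is the first claim.

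Now $Y'$ is bounded, $\psi=O(\epsilon^2)$, and $Y''$ is bounded. So $Y'\to0$. Integrating (3.2) on $[s,s+1]$, we see that $\nabla\Phi(Y)\to0$. The derivative of $|Y'|^2/2-\Phi(Y)$ is $\gamma|Y'|^2+\langle\psi,Y'\rangle$, which is integrable. So $\Phi(Y)$ has a limit $\Phi_\infty$.

*The convergence.* Łojasiewicz's inequality [Loj] states that near any point $p$ an analytic function satisfies $|\Phi-\Phi(p)|^\theta\leq K|\nabla\Phi|$ for some $\theta\in[1/2,1)$. We cover the limit set of $Y$ by finitely many such neighborhoods, and obtain $|\Phi(Y)-\Phi_\infty|^\theta\leq K|\nabla\Phi(Y)|$ for large $s$. For a small $\delta>0$ let
$$\Psi=\Phi(Y)-\Phi_\infty-\tfrac12|Y'|^2-\delta\langle\nabla\Phi,Y'\rangle+\epsilon^2,\qquad \rho=|Y'|+|\nabla\Phi|+\epsilon.$$
By (3.2),
$$-\Psi'=\gamma|Y'|^2+\delta\bigl(|\nabla\Phi|^2+\gamma\langle\nabla\Phi,Y'\rangle+\langle\nabla^2\Phi\,Y',Y'\rangle\bigr)+2(1-\beta)\epsilon^2+o(\epsilon^2)\geq\kappa\rho^2.$$
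As $\Psi\to0$, we have $\Psi>0$. Moreover $\Psi^\theta\leq K\rho$. Hence $-(\Psi^{1-\theta})'\geq\kappa\rho$. So $\rho$ is integrable and $Y$ converges. QED

**3.2. Remark.** We claim no novelty for this proposition. The first two steps go back to Sundman [Sun] and Sperling [Spe]. The convergence is the absence of infinite spin, proved in [MoM] for an isolated planar central configuration and in [WaY] in general. We gave a proof because we need the statement for continued solutions and for perturbed laws. The function $\Psi$ comes from the method of Simon [Sim] and of Haraux and Jendoubi [HaJ].

## 4. The collisions do not separate the phase space

Collision orbits have been described by invariant manifolds since McGehee [McG] (see [Sa2], [Yu]). The following statement of this kind holds for all the collisions, whether total, partial or simultaneous.

**4.1. Theorem.** Take a weakly singular law and a partition of the bodies into $k<N$ clusters. Consider the solutions which tend in a finite time to a collision with these clusters. Their initial states are contained in a countable union of Lipschitz images of subsets of $\mathbb R^{2n+1-\nu}$, where $\nu=d(N-k)$.

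**Proof.** We complete (3.2) with
$$w'=\tau\dot w,\qquad (\dot w)'=\tau\nabla_wW,\qquad \epsilon'=-(1-\beta)\epsilon,\qquad\text{where }\tau=\epsilon^{1/(1-\beta)}.$$
This is an autonomous system in the $2n+1$ variables $(Y,Y',w,\dot w,\epsilon)$. It does not involve $t_*$. By Proposition 3.1 each of our solutions converges to a point $P=(Y_*,0,q_*,\dot w_*,0)$, where $Y_*$ is a critical point of $\Phi$.

Near $P$, the terms $\psi$, $\tau\dot w$ and $\tau\nabla_wW$ are $O(\epsilon^2)$ and their first derivatives are $O(\epsilon)$. This follows from the bounds on $r\chi'$ and $r^2\chi''$ and from $\beta>1/2$. We extend these terms by zero for $\epsilon\leq0$. We get a $C^1$ vector field vanishing at $P$. Let $L$ be its linearization. For each of the $\nu$ eigenvalues $\ell$ of the Hessian of $\Phi$ at $Y_*$, the two roots of
$$\lambda^2-\gamma\lambda-\ell=0$$
are eigenvalues of $L$. Their sum $\gamma$ is positive. So $L$ has at least $\nu$ eigenvalues with positive real part.

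Split the vectors as $\eta=\eta^++\eta^0$ along the two invariant subspaces where the real parts of the eigenvalues are respectively positive and non-positive. There are Euclidean norms on these subspaces and a $\kappa>0$ such that
$$\langle L\eta^+,\eta^+\rangle\geq4\kappa|\eta^+|^2,\qquad \langle L\eta^0,\eta^0\rangle\leq\kappa|\eta^0|^2.$$
Let $\eta$ be the difference of two solutions in a small open ball $\mathcal N$ centered at $P$, and let $Q=|\eta^+|^2-|\eta^0|^2$. If $\mathcal N$ is small enough,
$$Q'\geq7\kappa|\eta^+|^2-3\kappa|\eta^0|^2\geq3\kappa Q.$$
If both solutions stay in $\mathcal N$ for all future times, $Q$ is bounded, so $Q\leq0$. Therefore the points whose future stays in $\mathcal N$ form a Lipschitz graph over a subset of the second subspace. This subspace has dimension at most $2n+1-\nu$.

Countably many balls $\mathcal N$ cover all the possible points $P$. Each of our solutions is in one of the corresponding graphs at some rational time $t<t_*$. Where $\epsilon>0$, the state is an analytic function of $(Y,Y',w,\dot w,\epsilon)$. The initial state is its image by $\phi_{-t}$, which is analytic on an open set. QED

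**4.2. Definition.** We denote by $B\subset\mathcal P$ the set of states whose maximal solution stops at a finite time $t_*>0$, with a finite action on $[0,t_*)$.

**4.3. Proposition.** In both cases of Definition 2.2, the $(2n-1)$-dimensional Hausdorff measure of $B$ is zero. If $\mathcal W\subset\mathcal P$ is open and connected, then $\mathcal W\setminus B$ is connected and dense in $\mathcal W$.

**Proof.** As the action is finite, $q(t)$ has a limit $q_*$ at $t_*$. If $q_*$ were not in $\Delta$, the velocity would also converge and the solution would go on. So $q_*\in\Delta$. We examine the types of laws.

For a weakly singular law it is enough, by Theorem 4.1, to check that $\nu\geq3$. This is clear if $d\geq3$. For Newton's law in the plane we should exclude $\nu=2$, which is a simple binary collision. In this situation Proposition 3.1 shows that $|\varrho|$ is of order $\tau^{2/3}$, so that $\sigma$ has a finite limit. By (3.3) $e$ is bounded, and then so is $z_\sigma$. The solution of (3.1) stays in a compact set during a bounded interval of $\sigma$, and so it does not stop.

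For a strongly singular law, the energy relation gives $r_{ij}^{-2}\leq K(|\dot q|^2+1)$. Then $\dot r_{ij}/r_{ij}$ is integrable, and $r_{ij}$ does not tend to zero. So $B$ is empty.

With a repulsive core, $U\to-\infty$ would contradict $U+h\geq0$. So $B$ is again empty.

For a regular law the flow extends as a $C^1$ flow on $E\times E$. The set $B$ is contained in the union of the orbits through $\Delta\times E$, which has dimension at most $2n-d+1\leq2n-2$.

The density of $\mathcal W\setminus B$ is now clear. Take two points outside $B$ in a ball contained in $\mathcal W$. The radial projection from either point is locally Lipschitz, so it sends $B$ onto a set of measure zero of the sphere. Thus almost every point of the ball is joined to both points by segments which avoid $B$. A chain of balls gives the connectedness. QED

## 5. The continuation of a family

In the absolute case let $\Gamma(x)=x$. In the relative case let $\Gamma(x)$ be the matrix of the scalar products of the $2N$ vectors $q_i$, $v_i$.

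**5.1. Proposition.** Let $x_0$ be a point of a family where $\mu$ is a submersion. Let $\Lambda$ be a small open ball centered at $\mu(x_0)$, on which the functions $T$ and $J$ of Lemma 2.4 are defined and bounded. Let $\mathcal W$ be the connected component of $\mu^{-1}(\Lambda)$ which contains $x_0$. Then, for any $x\in\mathcal W\setminus B$, the state $\phi_T(x)$ is defined, and
$$\Gamma\bigl(\phi_T(x)\bigr)=\Gamma(x),\qquad\int_0^T|\dot q|^2dt=J, \tag{5.1}$$
where $T$ and $J$ are evaluated at $\mu(x)$.

**Proof.** Let $\mathcal G$ be the interior of the set of points of $\mathcal W$ where the conclusion holds. It contains $x_0$. Let $x\in\mathcal W\setminus B$ be the limit of a sequence of points $x_j\in\mathcal G$. We will show that $x\in\mathcal G$.

Suppose that the solution from $x$ stops at a time $t_*\leq T(\mu(x))$. Any $t<t_*$ is less than $T(\mu(x_j))$ for large $j$. The action on $[0,t]$ is continuous with respect to the initial state, so it is at most $\sup J$. The action on $[0,t_*)$ is thus finite, and $x\in B$, a contradiction.

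So the solution goes beyond $T$. By continuity, the mutual distances at time $T$ are the same as at time $0$, and $T$ is not an instant of collision. Both sides of the identities (5.1) are then analytic on a ball centered at $x$. They agree on an open subset of this ball, and consequently on the ball. So $x\in\mathcal G$.

The non-empty set $\mathcal G\setminus B$ is thus open and closed in $\mathcal W\setminus B$, which is connected by Proposition 4.3. QED

**5.2. Remark.** A non-collision singularity has an infinite action, since the configuration has no limit. The proof shows that the continuation never meets one.

## 6. Newton's law

**6.1. Theorem.** Consider the Newtonian $N$-body problem in the plane or in space, with $N\geq3$, arbitrary positive masses, and the center of mass at rest at the origin. The initial states of the solutions which are periodic up to a rotation form a meagre set of measure zero. In particular, so do the initial states of the periodic solutions.

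The number of bodies enters through the following lemma, which is false for $N=2$.

**6.2. Lemma.** Let $x_0$ be a state with energy $h<0$, angular momentum $c\neq0$, and $\langle q,v\rangle\neq0$. Then $\langle q,v\rangle$ is unbounded on the connected component of $\{H=h,\ C=c\}$ which contains $x_0$.

**Proof.** Let $\mathcal S=\{H\leq h,\ C=c\}$. Adding to $v$ a multiple of $q$ does not change $C$. For a state of $\mathcal S$, there are two such additions, possibly equal, which bring the energy to $h$. They give to $\langle q,v\rangle$ the values
$$\pm\bigl(\langle q,v\rangle^2+2I(h-H)\bigr)^{1/2}.$$
They define two continuous maps from $\mathcal S$ to $\{H=h,\ C=c\}$, one of which fixes $x_0$. So it is enough to reach arbitrarily large values of $I(h-H)$ along paths in $\mathcal S$ starting from $x_0$.

We first remove progressively the component of $v$ along $q$. Now $H<h$.

If $d=3$, we then multiply the components along $c$ of all the positions and velocities by a factor decreasing from 1 to 0. This keeps $C=c$, does not increase $|v|$, and does not decrease $U$. The limiting configuration is not zero, since $c\neq0$. If it is in $\Delta$, then $I(h-H)\to+\infty$ and we are done. If not, we have reached a planar state.

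In the plane $\mathbb C$ we have $C=\langle iq,v\rangle$. We move $v$ along a segment to its orthogonal projection on $\mathbb Riq$. The state is now of the form
$$q=\rho\hat q,\qquad v=\frac c\rho\,i\hat q,\qquad|\hat q|=1,\qquad H=\frac{c^2}{2\rho^2}-\frac{U(\hat q)}\rho.$$
For a given $\hat q$, the values of $\rho>0$ such that $H<h$ form an interval. This interval is non-empty if and only if $U(\hat q)>|c|\sqrt{-2h}$, and it then contains $c^2/U(\hat q)$. So we can move $\hat q$ freely in a connected component $\mathcal C$ of the open subset $U>|c|\sqrt{-2h}$ of the unit sphere.

If $U$ were bounded on $\mathcal C$, it would have a local maximum at some $\hat q\in\mathcal C$. A classical argument excludes this. As $N\geq3$, there is a unit vector $p\in E$ orthogonal to $\hat q$ and to $i\hat q$. On the complex line $\zeta\mapsto\hat q+\zeta p$, the function $U$ is locally a sum of squared moduli of holomorphic functions. So $\log U$ is subharmonic, and
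$$\log(\sqrt I\,U)=\tfrac12\log(1+|\zeta|^2)+\log U$$
has a positive Laplacian. It has no local maximum at $\zeta=0$.

Thus we reach arbitrarily large values of $U(\hat q)$. We may then move $\rho$ to 1, where $I(h-H)=h-c^2/2+U(\hat q)$. QED

**Proof of Theorem 6.1.** We are in the relative case. By Lemma 2.3 it is enough to exclude a family. In a family we may choose a state $x_0$ with $C\neq0$, $\langle q,v\rangle\neq0$, and a non-collinear configuration.

The variations of $v$ give all the variations of $C$. The variation of $v$ in the direction $q$ changes $H$ without changing $C$. So $\mu$ is a submersion at $x_0$. By Lemma 2.4, $J=-2hT$ and $h<0$.

We apply Proposition 5.1. For $x\in\mathcal W\setminus B$ we have $I(T)=I(0)$, so $\dot I$ vanishes somewhere on $[0,T]$. By (2.2),
$$2|\langle q,v\rangle|=|\dot I(0)|\leq\int_0^T|\ddot I|\,dt\leq J+2|h|T=2J.$$
By density, $\langle q,v\rangle$ is bounded on $\mathcal W$. But $\mathcal W$ contains the component considered in Lemma 6.2. This is a contradiction. QED

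**6.3. Remark.** A solution which is periodic up to a reflection, or up to a permutation of equal masses, is periodic up to a rotation with a multiple of the period. A solution which is periodic only after the regularization of some collisions lies in the set of measure zero given by Theorem 4.1. So these wider notions of periodicity do not change the conclusion.

## 7. The other laws

**7.1. Theorem.** Consider $N\geq3$ bodies in $\mathbb R^d$, $d\geq3$, with arbitrary positive masses and an admissible law. If the law is not Hooke's, the initial states of the periodic solutions form a meagre set of measure zero. If it is Hooke's, all the solutions are periodic.

The last claim is clear, since (2.1) is then $\ddot q=-2bMq$, where $M$ is the total mass. For the first one, we are in the absolute case. A general law may have potential wells, and the continuation at a fixed energy may stay in a compact set. We will lower the energy down to the bottom of the well.

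**The Hill regions.** Let $\hat E=E$ if the law is regular and $\hat E=E\setminus\Delta$ otherwise. Then (2.1) defines a $C^1$ flow on $\hat E\times E$, which we still denote by $\phi_t$. Let $\mathcal H_h(p)$ be the connected component containing $p$ of the set $\{q\in\hat E:\ U+h\geq0\}$. We say that it is *periodic of type $(T,J)$* if it is compact, and if all the solutions of energy $h$ starting from it admit the period $T$, with action $J$ on this period.

**7.2. Lemma.** Let $\Omega$ be the generator of the rotations in a coordinate plane of $\mathbb R^d$. A periodic solution with action $J$ on a period satisfies $|\langle\Omega q,v\rangle|\leq J/(2\pi)$. If these inequalities hold, for all the coordinate planes, at all the states of energy $h$ with a given configuration $q$, then
$$|q|^2\bigl(h+U(q)\bigr)\leq\frac{d\,J^2}{16\pi^2}. \tag{7.1}$$

**Proof.** The quantity $\langle\Omega q,\dot q\rangle$ is constant. If $\bar q$ is the mean value of $q$ on a period, Wirtinger's inequality gives
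$$T|\langle\Omega q,\dot q\rangle|=\Bigl|\int_0^T\langle\Omega(q-\bar q),\dot q\rangle\,dt\Bigr|\leq\frac T{2\pi}J.$$
Taking $v$ parallel to $\Omega q$, we get $2(h+U)|\Omega q|^2\leq J^2/(4\pi^2)$. We add these inequalities for the $d(d-1)/2$ planes, using $\sum|\Omega q|^2=(d-1)|q|^2$. QED

**7.3. Lemma.** Let $(p,v)$ be a state in a family, with $v\neq0$ and energy $h_0$. For all $h$ near $h_0$, the region $\mathcal H_h(p)$ is periodic of type $(T(h),J(h))$, where $T$ and $J$ are the functions of Lemma 2.4.

**Proof.** We apply Proposition 5.1. Let $\mathcal D_h$ be the component containing $p$ of the open set $\{q\in\hat E:\ U+h>0\}$. The states of energy $h$ over $\mathcal D_h\setminus\Delta$ form a connected set which meets $\mathcal W$. So they are in $\mathcal W$. By density they satisfy the first inequalities of Lemma 7.2. Thus (7.1) holds on $\mathcal D_h$, with $J=J(h)$.

Take $h'$ slightly larger than $h$. On $\mathcal D_h\subset\mathcal D_{h'}$ we have $h'+U>h'-h$. So (7.1) at energy $h'$ shows that $\mathcal D_h$ is bounded.

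Let us show that its closure in $E$ is contained in $\hat E$. This is clear for a regular law and for a repulsive core. For a weakly or strongly singular law, suppose that a point $q_*\in\Delta$ is in the closure. If $\mathcal N$ is a small ball centered at $q_*$, then $\mathcal N\setminus\Delta$ is connected and $U+h>0$ there. So $\mathcal N\setminus\Delta\subset\mathcal D_h$. As $N\geq3$, the ball contains a non-zero point of $\Delta$. Near this point $|q|^2U$ is unbounded, which contradicts (7.1).

As $\mathcal H_h(p)\subset\mathcal D_{h'}$ for $h'>h$, the region $\mathcal H_h(p)$ is compact. The solutions of energy $h$ starting from it are defined for all times. Their initial states are limits of points of $\mathcal W\setminus B$, and (5.1) passes to the limit. QED

The next lemma is a relative of Weinstein's relation [Wei] between length and volume on a manifold all of whose geodesics are closed. We say that a compact region $\mathcal H_h$ is *smooth* if it contains no critical point of $U$ with $U=-h$. It is then a manifold with boundary which varies continuously with $h$. The function
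$$\mathcal V(h)=\int_{\mathcal H_h}(h+U)^{n/2}dq$$
is then $C^1$ near $h$, with
$$\frac{d\mathcal V}{dh}=\frac n2\int_{\mathcal H_h}(h+U)^{n/2-1}dq.$$

**7.4. Lemma.** In Lemma 7.3, if $\mathcal H_{h_0}(p)$ is smooth, then $J^n/\mathcal V$ is constant near $h_0$.

**Proof.** The time average of $|v|^2$ is $J/T$ on each solution. So $J/T$ is also the average of $|v|^2=2(h+U)$ for the invariant Liouville measure on the part of the energy level lying over $\mathcal H_h$. This measure projects to a constant multiple of $(h+U)^{n/2-1}dq$. Therefore $J/T=n\mathcal V/(d\mathcal V/dh)$. We conclude with $T=dJ/dh$. QED

**Proof of Theorem 7.1.** By Lemma 2.3 we may assume that there is a family, and we should prove that the law is Hooke's.

The critical values of $U$ on $\hat E$ have measure zero. This is Sard's theorem, applied if the law is regular to each stratum of the arrangement $\Delta$, on which $U$ is analytic. So Lemma 7.3 gives a smooth periodic region $\mathcal H_{h_0}$. Let $p$ be a point where $U$ is maximal on this region, and let $h_*=-U(p)<h_0$.

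For $h_*\leq h\leq h_0$ we write $\mathcal H_h=\mathcal H_h(p)$. These compact connected sets increase with $h$. For $h<h_0$, the set $\mathcal H_h$ is the intersection of the $\mathcal H_{h'}$ with $h'>h$. As $p$ is a critical point, there is by compactness a largest $h_1\in[h_*,h_0)$ such that $\mathcal H_{h_1}$ is not smooth. We extend $J$ and $T$ to $(h_1,h_0]$ by
$$J(h)=J(h_0)\Bigl(\frac{\mathcal V(h)}{\mathcal V(h_0)}\Bigr)^{1/n},\qquad T=\frac{dJ}{dh}. \tag{7.2}$$

*First step: $\mathcal H_h$ is periodic of type $(T(h),J(h))$ for all $h\in(h_1,h_0]$.* This is true near $h_0$ by Lemmas 7.3 and 7.4. Suppose that it is true on $(h_2,h_0]$, with $h_2>h_1$. It is then true at $h_2$ by continuity.

The states of energy $h_2$ over the interior of $\mathcal H_{h_2}$, with configuration outside $\Delta$, form a hypersurface. By Proposition 4.3 one of them, say $x$, is not in $B$. Its solution has no collision, so the flow is analytic along it. Near $(x',t)=(x,T(h_2))$, the equation
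$$\bigl(\phi_t(x')-x'\bigr)\cdot X_H(x)=0$$
defines an analytic implicit function $t=\tilde T(x')$. Where $H(x')>h_2$, uniqueness gives $\tilde T(x')=T(H(x'))$, and so $\phi_{\tilde T(x')}(x')=x'$. By analyticity this identity holds on a neighborhood of $x$, which is thus a family. Lemmas 7.3 and 7.4 now extend the claim to the energies slightly below $h_2$.

*Second step: $h_1=h_*$.* Suppose that $h_1>h_*$. Then $\mathcal H_{h_1}$ contains a neighborhood of $p$. As $h$ decreases to $h_1$, both $\mathcal V$ and $d\mathcal V/dh$ have finite positive limits. So $T$ has a finite positive limit $T_1$.

Let $p_1\in\mathcal H_{h_1}$ be a critical point with $U(p_1)=-h_1$. By the first step, the states $(p_1,v)$ with small $v\neq0$ are periodic, with a period tending to $T_1$ as $v\to0$. So all the solutions of the linearized equation $\ddot\eta=\nabla^2U(p_1)\eta$ which vanish at time $0$ vanish at time $T_1$. This forces $\nabla^2U(p_1)$ to be negative definite. Then $p_1$ is an isolated point of $\mathcal H_{h_1}$. This is absurd, since this set is connected and contains $p\neq p_1$.

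*Third step: $p=0$.* The set $\mathcal H_{h_*}$ is contained in a level set of $U$, which is analytic and non-constant on the connected set $E\setminus\Delta$. So it has measure zero. As $h\to h_*$,
$$\mathcal V(h)\leq(h-h_*)^{n/2}\,\mathrm{vol}(\mathcal H_h)=o\bigl((h-h_*)^{n/2}\bigr).$$
By (7.2), $J^2=o(h-h_*)$. Inequality (7.1) at $q=p$ now reads $|p|^2(h-h_*)=o(h-h_*)$. So $p=0$. As $p\in\hat E$, the law is regular.

*Last step.* For a regular law, the planar motions with $q_2=\dots=q_N$ form an invariant subsystem. On this subsystem $\varrho=q_1-q_2$ satisfies the central force equation $\ddot\varrho=M\,\nabla u(|\varrho|)$, and $U$ is a function of $r=|\varrho|$.

Fix $h\in(h_*,h_0)$. As $\mathcal H_h(0)$ is compact, $U+h$ is positive on an interval $0\leq r<r_1$ and vanishes at $r_1$. A maximum point of $r^2(U+h)$ on this interval is the radius of a circular solution of energy $h$. By the first two steps, all the neighboring solutions of the central force equation are periodic, with a continuous period.

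We now use Bertrand's theorem in its local form: *if a circular solution of a planar central force problem with analytic force function has a neighborhood filled with periodic solutions, then this function is, up to an additive constant, a positive multiple of $1/r$ or of $-r^2$.* This is the Euclidean case of Darboux's theorem ([Dar], see [AlZ], Theorem 7.5 and 8.2, and also [FeK]). Only the second law is regular. QED

**7.5. Remark.** For a strongly singular law or a repulsive core, $B$ is empty and the proof also works for $d=2$. The theorem is false for $d=1$: with equal masses and $u=-r^2-r^{-2}$, all the solutions are periodic (see [Cal]).

We have not treated the laws such as $-\log r$, or $-r^{\alpha}$ with $0<\alpha<2$, which are not admissible. Nor have we treated, in the plane, the regular laws and the weakly singular laws other than Newton's. There the binary collisions form hypersurfaces, which we do not know how to cross in general.

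## 8. Timeline

1873. Bertrand [Ber] singles out the laws of Newton and Hooke by the closing of the orbits.

1877. Darboux [Dar] extends the question to the surfaces of revolution.

1906. Levi-Civita [LeC] regularizes the planar binary collisions by $z\mapsto z^2$.

1912. Sundman [Sun] continues for all times the solutions of the 3-body problem with non-zero angular momentum.

1970. Sperling [Spe] gives the asymptotic size of the colliding clusters for $N$ bodies.

1973. Saari [Sa1] completes his proof that the Newtonian collisions have measure zero.

1974. McGehee [McG] replaces a triple collision by an invariant manifold.

1992. Xia [Xia] constructs non-collision singularities with five bodies.

1998. Herman [Her] asks if the non-wandering set of the $N$-body problem is nowhere dense in each energy level.

2022. Albouy and Zhao [AlZ] deduce all of Darboux's systems from the Kepler problem.

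2023–2026. Moeckel and Montgomery [MoM], then Wang and Yu [WaY], exclude the infinite spin at a collision.
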